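\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\pf}{\noindent{\sl Proof:}\ }
\newcommand{\qed}{$\enspace\square$\medskip}
\newcommand{\rem}{\noindent{\bf Remark.}\ }
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CExt}{{\mathcal E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
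\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\centerline{\Large\bf Stability and factoriality on a noncommutative $\PP^3$}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $A$ be a connected graded algebra, generated in degree one, which is Auslander regular and Cohen--Macaulay of dimension four. It defines a noncommutative projective space of dimension three. We prove that the Bayer--Macr\`i--Toda inequality for the third Chern character holds on this space, with the same constants as on the ordinary $\PP^3$. We deduce that its derived category carries Bridgeland stability conditions.

As an application we obtain an analogue of the Auslander--Buchsbaum theorem: every reflexive two-sided ideal of $A$, or of a filtered deformation of $A$, is generated by a normal element. The proofs work in any characteristic. They use no classification of the algebras $A$ and no assumption on their centers.
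\end{abstract}

\centerline{\bf Table of Contents}
\begin{center}\small
\begin{tabular}{ll}
1.& Introduction\\
2.& Sheaves and planes\\
3.& Slope semistable sheaves\\
4.& Tilt semistable complexes\\
5.& Construction of stability conditions\\
6.& Proof of the factoriality theorem\\
7.& Appendix: Generalities on slopes
\end{tabular}
\end{center}

\section{Introduction}

\subsection{Noncommutative $\PP^3$}

We work over an algebraically closed field $\kk$. Let $A=\kk\oplus A_1\oplus A_2\oplus\cdots$ be a noetherian graded algebra. Following [AZ], a {\em sheaf} on $X={\sf Proj}\,A$ is a finitely generated graded right $A$-module, considered modulo finite dimensional modules. Sheaves form an abelian category $\coh(X)$, whose bounded derived category is denoted $D^b(X)$. The module $A(n)$ gives a sheaf $\CO(n)$, and $H^i(E)=\Ext^i(\CO,E)$.

\begin{definition}\label{def}
We call $X$ a {\em noncommutative $\PP^3$} if $A$ is generated by $A_1$, is Auslander regular of global dimension $4$, and is Cohen--Macaulay. Thus, for each nonzero finitely generated graded left or right module $M$,
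$$
\min\{i\mid\Ext^i_A(M,A)\ne0\}=4-\GK M,\qquad \GK\Ext^i_A(M,A)\le4-i .
$$
\end{definition}

Such an algebra is an Artin--Schelter regular domain [Le]. By [LPWZ, Proposition 1.4], its Hilbert series is
\begin{equation}\label{hilb}
h_A(t)=\frac1{(1-t)^4\,q(t)},\qquad q(t)=1,\quad 1+t,\quad\text{or}\quad(1+t)(1+t+t^2),
\end{equation}
and its Gorenstein parameter is $l=4+\deg q$. All three cases are allowed below. Examples are the four-dimensional Sklyanin algebras, quantum $2\times2$ matrices, homogenized enveloping algebras of three-dimensional Lie algebras, and the non-Koszul algebras of [LPWZ]. No classification will be needed.

We encode Chern characters as follows. For $E\in D^b(X)$ and a polynomial $\varphi(x)$ of degree $\le3$, define $\la\varphi,E\ra$ to be additive in $E$, with
$$
\la\varphi,\CO(n)\ra=\varphi(n).
$$
In traditional notation, $\la x^i,E\ra=i!\,\ch_i(E)$. The rank, degree, slope and discriminant are
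$$
r=\la1,E\ra,\qquad d=\la x,E\ra,\qquad\mu=d/r,\qquad\Delta=d^2-r\la x^2,E\ra .
$$

\subsection{Stability conditions}

Baranovsky, Ginzburg and Kuznetsov [BGK] described framed torsion free sheaves on certain noncommutative planes by quiver data, and pointed out the lack of a general moduli theory for sheaves on noncommutative varieties. Such a theory begins with a notion of stability and with bounds on the Chern characters of semistable objects. For noncommutative planes these are available, see [NS], [DV], [LZ]. We supply them in dimension three.

We use the construction of [BMT]. Fix rational numbers $\beta$ and $w>0$, and put
$$
c=c_\beta=\la x-\beta,E\ra,\qquad f=\la(x-\beta)^2-w,E\ra,\qquad g=\la(x-\beta)^3,E\ra .
$$
Let $\CB_\beta\subset D^b(X)$ be the tilt of $\coh(X)$ at the slope $\mu=\beta$ (see \S7 for the terminology). It carries the slope function $\nu_{\beta,w}=f/c$. Our first main result is

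\begin{theorem}\label{bmt}
Let $X$ be any noncommutative $\PP^3$. Every $\nu_{\beta,w}$-semistable object of $\CB_\beta$ satisfies $\Delta\ge0$ and
$$
Q_0:=f^2+wrf+wc^2-cg\ \ge\ 0 .
$$
\end{theorem}

For $w=\alpha^2$ this is the Bayer--Macr\`i--Toda inequality, in the form given in [BMS]:
$$
\alpha^2\Delta+4(\ch_2^\beta)^2-6\ch_1^\beta\ch_3^\beta\ge0 .
$$
It is sharp, being an equality for the sheaves $\CO(n)$. Now let $\CA_{\beta,w}$ be the tilt of $\CB_\beta$ at the slope $\nu_{\beta,w}=0$.

\begin{theorem}\label{stab}
For every rational $s>w$, the heart $\CA_{\beta,w}$ and the central charge $Z_s=(sc-g)+\sqrt{-1}\,f$ form a Bridgeland stability condition on $D^b(X)$. It has the support property with respect to the lattice of Chern characters. Simple zero-dimensional sheaves are stable of phase one.
\end{theorem}

By [Br], these stability conditions lie in a complex manifold of dimension four.

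For the commutative $\PP^3$, the inequality and the existence of the stability conditions are due to [BMT] and Macr\`i [Ma], and the support property to [BMS]. A Bogomolov inequality and tilt stability for a sheaf of Clifford algebras on $\PP^3$ appear in [BLMS]. For general existence results on commutative projective varieties, see [L+].

\subsection{Unique factorization}

An element $a$ of a ring $U$ is {\em normal} if $aU=Ua$. A noetherian integrally closed commutative domain is factorial exactly when its reflexive ideals are principal, and regular local rings are factorial by the Auslander--Buchsbaum theorem. The statement for one-sided ideals fails for noncommutative rings: the ideal classes of the Weyl algebra fill out the Calogero--Moser spaces, see [BGK]. Our second main result is that it holds for two-sided ideals.

\begin{theorem}\label{ufd}
Let $A$ be as in Definition \ref{def}, and let $U=\bigcup_{n\ge0}U_n$ be a filtered algebra with $\gr U\cong A$, for instance $U=A$. Every nonzero two-sided ideal of $U$ which is reflexive as a right module is generated by a normal element.
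\end{theorem}

The ring $U$ is a maximal order, by [St] and [MR, 5.1.6]. Hence its reflexive fractional ideals form a free abelian group on the nonzero reflexive primes, and we obtain

\begin{corollary}
Every non-scalar normal element of $U$ is a product of normal elements generating prime ideals. The factors are unique up to order and scalars.\qed
\end{corollary}

Noncommutative unique factorization goes back to [CJ]. It is known for many generic quantum algebras with a torus action [LLR]. Braun and Hajarnavis [BH] showed that the center of a smooth PI algebra with trivial $K_0$ has torsion class group. Theorem \ref{ufd} requires neither a torus action nor a polynomial identity.

All three theorems rest on the Bogomolov inequality $\Delta\ge0$ for slope semistable sheaves. Its classical proofs use tensor powers, the Frobenius map or restriction to surfaces, none of which is available on $X$. In \S3 we argue instead with elementary modifications along many planes of a pencil at once. A Bertini type statement, Proposition \ref{bertini}, makes these modifications independent of each other. The passage to Theorems \ref{bmt} and \ref{stab} adapts the strategy of [Ma], [BMS] and [Li1]; describing walls by polynomials with real roots is an idea from [Li2]. Finally, we show that a two-sided reflexive ideal has discriminant zero, and that Theorem \ref{bmt} then forces it to be free.\medskip

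\rem The noetherian, Auslander and Cohen--Macaulay conditions are expected to hold for every Artin--Schelter regular algebra. Here they are hypotheses. We do not construct moduli spaces, and we prove nothing in higher dimension, where the argument of Lemma \ref{force} breaks down. $\lozenge$

\section{Sheaves and planes}

\subsection{Duality and Chern characters}

The opposite algebra $A^{op}$ also satisfies Definition \ref{def}, so everything below applies to sheaves of left modules as well. The dimension of a sheaf is the GK-dimension of the corresponding module minus one. Let $\CExt^i(E,\CO)$ be the left sheaf defined by $\Ext^i_A(-,A)$, and put $E^*=\CExt^0(E,\CO)$.

A graded module $M$ has a finite free resolution, so $h_M/h_A=\sum u_nt^{-n}$ is a Laurent polynomial, and $\la\varphi,M\ra=\sum u_n\varphi(n)$. This Laurent polynomial vanishes to order exactly $4-\GK M$ at $t=1$. In particular $\la\varphi,-\ra$ is well defined on $D^b(X)$. For any real $a,b$ one has
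\begin{equation}\label{disc}
\Delta(E)=c_a(E)\,c_b(E)-r(E)\,\la(x-a)(x-b),E\ra .
\end{equation}
For $r>0$ this says that $\la\varphi,E\ra=r\varphi(\mu)-\Delta/r$ for every monic quadratic $\varphi$.

We recall from [AZ] that Ext groups of sheaves are finite dimensional, that $H^{>0}(E(n))=0$ for $n\gg0$, and that $H^0(\CO(n))=A_n$ and $H^1(\CO(n))=H^2(\CO(n))=0$. Serre duality ([YZ], [DV, Appendix A]) gives
\begin{equation}\label{serre}
\Hom(\CO(n),E[i])^\vee\cong\Hom(E,\CO(n-l)[3-i]),\qquad E\in D^b(X).
\end{equation}

Call a sheaf {\em small} if it has dimension $\le1$. A sheaf is {\em torsion free} if it has no nonzero subsheaf of rank zero, and {\em reflexive} if $E=E^{**}$.

\begin{proposition}\label{basic}
{\rm(1)} If $T\ne0$ has dimension $j$, then $\la x^i,T\ra=0$ and $\Ext^i(T,\CO(n))=0$ for $i<3-j$, while $\la x^{3-j},T\ra$ is a positive integer.

{\rm(2)} If $E$ is torsion free, then $E\subset E^{**}$ with small quotient, and $d(E^*)=-d(E)$.

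{\rm(3)} If $E$ is reflexive, then $\Ext^1(T,E)=0$ for all small $T$, and $\Delta(E^*)=\Delta(E)$.

{\rm(4)} Write $q(t)=\sum q_jt^j$ and $P(n)=(n+1)(n+2)(n+3)/6$. Then
$$
\bar\chi(E,m):=\sum\nolimits_{j=0}^{l-4}q_j\,\chi(E(m-j))=\la P(x+m),E\ra .
$$
\end{proposition}

\pf (1) The numerical claims follow from the order of vanishing above and the positivity of Hilbert functions. If $M$ represents $T$, then $\Ext^i(T,\CO(n))$ is the limit of the groups $\Ext^i_A(M_{\ge m},A)_n$, and these vanish by Definition \ref{def}.

(2) Since $A$ is an Ore domain, $E$ embeds in a sum of sheaves $\CO(n)$. So for $i>0$ the sheaf $\CExt^i(E,\CO)$ is an $\CExt^{i+1}$ of another sheaf, and is therefore small. The quotient $E^{**}/E$ is $\CExt^2$ of the transpose of $E$, and is small too. Dualizing a free resolution gives
$$
\sum\nolimits_i(-1)^i\la\varphi(x),\CExt^i(E,\CO)\ra=\la\varphi(-x),E\ra,
$$
whence $d(E^*)=-d(E)$.

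(3) There is an exact sequence $0\to E\to F_0\to F_1$, where $F_0,F_1$ are sums of sheaves $\CO(n)$. The first claim follows from $\Hom(T,F_0/E)=\Ext^1(T,F_0)=0$. Moreover the sheaves $\CExt^{>0}(E,\CO)$ now have dimension $\le0$, and the last formula gives the second claim.

(4) It is enough to take $E=\CO$. By (\ref{serre}), $\chi(\CO(n))=\dim A_n-\dim A_{-n-l}$. Now use (\ref{hilb}), the symmetry $q_j=q_{l-4-j}$, and $P(-n-4)=-P(n)$.\qed

\subsection{A pencil of planes}

Fix linearly independent $v_1,v_2\in A_1$. For $\lambda\in\kk$ define the {\em plane} $\Pi_\lambda$ by the exact sequence
\begin{equation}\label{plane}
0\longrightarrow\CO(-1)\xrightarrow{\ v_1+\lambda v_2\ }\CO\longrightarrow\Pi_\lambda\longrightarrow0 .
\end{equation}
The sheaf $\Pi_\lambda(y)$ has $r=0$, $d=1$ and $\la x^2,\Pi_\lambda(y)\ra=2y-1$. The sheaf $\CExt^1(\Pi_\lambda(y),\CO)$ is the corresponding plane for $A^{op}$, twisted by $1-y$. Put $p_n=\dim A_n-\dim A_{n-1}$. By (\ref{hilb}) this sequence is nondecreasing; it vanishes for $n<0$, and $p_0=1$.

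\begin{lemma}\label{planes}
{\rm(1)} $\Pi_\lambda$ has no nonzero small subsheaf, and all its proper quotients are small.

{\rm(2)} $h^0(\Pi_\lambda(n))=p_n$ and $H^1(\Pi_\lambda(n))=0$.

{\rm(3)} $\Ext^1(\Pi_{\lambda'}(y'),\Pi_\lambda(y))=0$ if $y'\ge y+2$.

{\rm(4)} If $G$ is reflexive and $0\to G\to G'\to\Pi_\lambda(y)\to0$ does not split, then $G'$ is torsion free.
\end{lemma}

\pf (1) The first claim follows from (\ref{plane}) and \ref{basic}(1). A nonzero subsheaf thus has $d\ge1$, so the quotient has $d=0$.

(2) and (3) follow in turn from (\ref{plane}).

(4) A nonzero subsheaf $T\subset G'$ of rank zero would embed in $\Pi_\lambda(y)$, and the extension would split over it. Its class would then come from $\Ext^1(\Pi_\lambda(y)/T,G)$, which is zero by (1) and \ref{basic}(3).\qed

The next result replaces the fact that a surface has finitely many components.

\begin{proposition}\label{bertini}
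Let $S$ be a sheaf of rank zero, and let $y\in\Z$.

{\rm(1)} $\Hom(S,\Pi_\lambda(y))=0$ for all but finitely many $\lambda$.

{\rm(2)} If $S$ has no nonzero small subsheaf, then $\Hom(\Pi_\lambda(y),S)=0$ for all but finitely many $\lambda$.
\end{proposition}

\pf (1) Let $W_n$ be the cokernel of the injective map
$$
\CO(-1)^{n}\to\CO^{n+1},\qquad(a_0,\dots,a_{n-1})\mapsto(v_1a_i+v_2a_{i-1})_{0\le i\le n},\qquad a_{-1}=a_n=0 .
$$
It has rank $1$ and degree $n$. By \ref{basic}(1) it has no nonzero small subsheaf. We claim that it is torsion free.

In the graded quotient ring of $A$ put $u=-v_1v_2^{-1}$. Let $L_j$ be the torsion free rank one sheaf given by the module $A+uA+\dots+u^jA$. Suppose that $d(L_{j+1})=d(L_j)$. Then $L_{j+1}/L_j$ is small, so the two sheaves have the same double dual $N$. Left multiplication $u:L_j\to L_{j+1}$ extends to an endomorphism of $N$. But $\End(N)$ is a finite dimensional domain, hence equals $\kk$. Thus $u\in\kk$, contradicting the independence of $v_1,v_2$. We conclude that $d(L_n)\ge n$.

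The map $(b_i)\mapsto\sum u^ib_i$ induces a surjection $W_n\to L_n$. Its kernel has rank zero and degree $\le0$, so it is small, and hence zero. This proves the claim.

By (\ref{plane}), the space $\Hom(S,\Pi_\lambda(y))$ is the kernel of
$$
v_1+\lambda v_2:\ \Ext^1(S,\CO(y-1))\to\Ext^1(S,\CO(y)).
$$
If it is nonzero for infinitely many $\lambda$, then this pencil of matrices annihilates a nonzero polynomial vector $\sum_{i<n}\xi_i\lambda^i$. The vector $(\xi_i)$ then lies in the kernel of $\Ext^1(S,\CO(y-1)^n)\to\Ext^1(S,\CO(y)^{n+1})$. That kernel is $\Hom(S,W_n(y))=0$, a contradiction.

(2) A nonzero map $\Pi_\lambda(y)\to S$ is injective, by \ref{planes}(1). The induced map $\CExt^1(S,\CO)\to\CExt^1(\Pi_\lambda(y),\CO)$ has its cokernel inside an $\CExt^2$, which is small. So this map is nonzero, and we apply (1) to $A^{op}$.\qed

\section{Slope semistable sheaves}

In this section, a {\em semistable} sheaf is a nonzero torsion free sheaf $E$ with $\mu(F)\le\mu(E)$ for all nonzero $F\subset E$. By \ref{basic}(2), the sheaves $E^*$ and $E^{**}$ are then semistable as well.

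\begin{proposition}\label{bog}
Every semistable sheaf has $\Delta\ge0$.
\end{proposition}

We argue by induction on the rank, for $A$ and $A^{op}$ together. So fix $r\ge1$ and assume the result in smaller ranks. Call a sheaf {\em bad} if it is reflexive and semistable of rank $r$, with $\Delta<0$. Since $\Delta(E^{**})\le\Delta(E)$, we have to show that there are no bad sheaves. We need three lemmas, of which the first is an argument of Langer [La].

\begin{lemma}\label{langer}
Let $G,G'$ be torsion free sheaves of rank $r$, one contained in the other, whose degrees differ by one. If $G$ is semistable and $\Delta(G')<1-r$, then $G'$ is semistable.
\end{lemma}

\pf Put $a=\mu(G)-1$ if $G'\subset G$, and $a=\mu(G)$ otherwise. Semistability of $G$ shows that all Harder--Narasimhan slopes of $G'$ lie in $[a,a+1]$. If $G'$ is not semistable, its factors have rank $<r$, so they have $\Delta\ge0$. Then $\la(x-a)(x-a-1),-\ra$ is nonpositive on each factor, and (\ref{disc}) gives $\Delta(G')\ge c_a(G')c_{a+1}(G')=1-r$.\qed

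Consider the following two conditions on a sheaf $E$. They allow one to modify $E$ downwards and upwards, respectively.
\begin{align*}
{\sf D}(y):&\quad\Hom(E,\Pi_\lambda(y))\ne0\ \text{ for infinitely many }\lambda;\\
{\sf U}(y):&\quad\Ext^1(\Pi_\lambda(y),E)\ne0\ \text{ for infinitely many }\lambda .
\end{align*}

\begin{lemma}\label{force}
A bad sheaf of slope $\mu$ satisfies ${\sf D}(y)$ for some $y<\mu$, or ${\sf U}(y')$ for some $y'\ge\mu+3$.
\end{lemma}

\pf Let $z$ be the integer with $\mu-1\le z<\mu$. By \ref{basic}(4),
$$
2\bar\chi(E,-z-3)-2\bar\chi(E,-z-4)=\la(x-z-1)(x-z-2),E\ra\ge-\Delta/r>0 .
$$
The $q_j$ are nonnegative. Hence $\chi(E(m+1))>\chi(E(m))$ for some $m=-y-l$ with $z+4-l\le y\le z$. Note that $y<\mu$ and $y+l\ge\mu+3$. By semistability and (\ref{serre}), the sheaves $E(m)$ and $E(m+1)$ have neither $H^0$ nor $H^3$. There are thus two possibilities.

If $h^2(E(m+1))>h^2(E(m))$, then $\dim\Ext^1(E,\CO(y-1))>\dim\Ext^1(E,\CO(y))$. Every $v_1+\lambda v_2$ has a kernel on the first space, and ${\sf D}(y)$ holds.

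If $h^1(E(m))>h^1(E(m+1))$, then every $v_1+\lambda v_2$ has a kernel on $\Ext^1(\CO(y+l),E)$, and ${\sf U}(y+l)$ holds.\qed

\begin{lemma}\label{key}
A bad sheaf $E$ of slope $\mu$ cannot satisfy both ${\sf D}(y)$ and ${\sf U}(y')$ with $y\le\mu$ and $y'\ge\mu+3$.
\end{lemma}

\pf Assume that it does, and fix $k>h^1(E(-y'))$.

We first construct torsion free sheaves $E=E^0\subset E^1\subset\dots\subset E^k$ such that $E^j/E$ is a direct sum of $j$ sheaves of the form $\Pi_\lambda(y')$. Given $E^j$, put $G=(E^j)^{**}$. By \ref{basic}(3), $G/E$ has no nonzero small subsheaf. By ${\sf U}(y')$ and \ref{bertini}(2) there are $\lambda$ and $\xi\in\Ext^1(\Pi_\lambda(y'),E)$ such that $\xi$ has nonzero image in $\Ext^1(\Pi_\lambda(y'),G)$. Let $E^{j+1}$ be the extension of $\Pi_\lambda(y')$ by $E^j$ induced by $\xi$. It is contained in the corresponding extension by $G$, which is torsion free by \ref{planes}(4).

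Next choose maps $\psi_i:E\to\Pi_{\lambda_i}(y)$, $1\le i\le k$, each nonzero on the common kernel $K$ of the preceding ones. This is possible by ${\sf D}(y)$ and \ref{bertini}(1), applied to $E/K$. By \ref{planes}(1) the map $(\psi_1,\dots,\psi_i)$ has small cokernel. By \ref{planes}(3) each $\psi_i$ extends to $E^k$. Let $E_{i,j}$ be the kernel of $(\psi_1,\dots,\psi_i)$ on $E^j$. In the Grothendieck group,
$$
[E_{i,j}]=[E]+j[\Pi_\lambda(y')]-i[\Pi_\lambda(y)]+[\text{a small sheaf}].
$$
A small sheaf has $\la x^2,-\ra\ge0$. Therefore
\begin{equation}\label{gain}
\begin{aligned}
\Delta(E_{j,j})&\le\Delta(E)-2rj(y'-y),\\
\Delta(E_{j+1,j})&\le\Delta(E)-2rj(y'-y)-2r(\mu-y)+1-r .
\end{aligned}
\end{equation}
In the chain
$$
E=E_{0,0}\supset E_{1,0}\subset E_{1,1}\supset E_{2,1}\subset\dots\subset E_{k,k}
$$
consecutive degrees differ by one, and every term after the first has $\Delta<1-r$. By Lemma \ref{langer}, the sheaf $E_{k,k}$ is semistable. Its slope is $\mu$.

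On the other hand $H^0(\Pi_\lambda(y-y'))=0$, so
$$
h^0(E_{k,k}(-y'))=h^0(E^k(-y'))\ge k-h^1(E(-y'))>0 .
$$
Thus $E_{k,k}$ contains $\CO(y')$ with $y'>\mu$, a contradiction.\qed

\noindent{\bf Proof of Proposition \ref{bog}.}
Let $E$ be bad. Suppose that it satisfies ${\sf U}(y')$ with $y'\ge\mu(E)+3$. A nonsplit extension $E'$ of $\Pi_\lambda(y')$ by $E$ is torsion free, so $d(E'^*)=d(E^*)-1$. Hence the connecting map $E^*\to\CExt^1(\Pi_\lambda(y'),\CO)$ is nonzero. So the bad left sheaf $E^*$ satisfies ${\sf D}(1-y')$, and $1-y'<\mu(E^*)$. By Lemma \ref{force}, after passing to $A^{op}$ if necessary, we may assume that $E$ satisfies ${\sf D}(y_0)$ with $y_0<\mu=\mu(E)$.

Let $E_1$ be the kernel of a nonzero map $E\to\Pi_\lambda(y_0)$. It is reflexive, since the small sheaf $E_1^{**}/E_1$ embeds in $\Pi_\lambda(y_0)$. As in (\ref{gain}), $\Delta(E_1)<1-r$. So $E_1$ is bad by Lemma \ref{langer}, and its slope is $\mu-1/r\ge y_0$. By \ref{bertini}(1) for $E/E_1$, it still satisfies ${\sf D}(y_0)$. Lemma \ref{key} now excludes the second alternative of Lemma \ref{force} for $E_1$. Hence $E_1$ satisfies ${\sf D}(y_1)$ with $y_1<\mu(E_1)$.

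Repeating this, we get an infinite chain of bad sheaves $E=E_0\supset E_1\supset\cdots$ with
$$
\mu(E_j)=\mu-j/r,\qquad E_j/E_{j+1}\subset\Pi_{\lambda_j}(y_j),\qquad y_j\le z_j:=\lceil\mu-j/r\rceil-1 .
$$
For fixed $m$ we have $H^0(E_j(m))=0$ when $j\gg0$. Since $p_n$ is nondecreasing and $z_{j+r}=z_j-1$, it follows that
$$
h^0(E(m))\le\sum_{j\ge0}p_{m+z_j}=\sum_{j=0}^{r-1}\dim A_{m+z_j}=h^0(F(m)),\qquad F=\bigoplus_{j=0}^{r-1}\CO(z_j).
$$
So $\bar\chi(E,m)\le\bar\chi(F,m)$ for $m\gg0$. But $F$ has rank $r$ and $d(F)<d(E)$. By \ref{basic}(4), $\bar\chi(E,m)-\bar\chi(F,m)=\frac12(d(E)-d(F))m^2+O(m)$, a contradiction.\qed

\section{Tilt semistable complexes}

\subsection{The categories $\CS(\varphi)$}

An object $E$ of $\CB_\beta$ has two cohomology sheaves. The sheaf ${\mathcal H}^{-1}(E)$ has Harder--Narasimhan slopes $\le\beta$, and ${\mathcal H}^0(E)$ has slopes $>\beta$, the value $+\infty$ being allowed. In particular $c_\beta\ge0$ on $\CB_\beta$.

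\begin{lemma}\label{heart}
{\rm(1)} The category $\CB_\beta$ is noetherian.

{\rm(2)} If $E\in\CB_\beta$ has $c=0$, then $f$, $\Delta$ and $Q_0$ are nonnegative on $E$. Moreover, $f(E)=0$ if and only if $E$ is a sheaf of dimension $\le0$.
\end{lemma}

\pf (1) Apply Lemma \ref{tilt}(2). An ascending chain of torsion free sheaves with small quotients lies in the double dual of its first term, so it stabilizes.

(2) Here ${\mathcal H}^0(E)$ is small, and ${\mathcal H}^{-1}(E)$ is zero or semistable of slope $\beta$. So $r\le0$, and $e=\la(x-\beta)^2,E\ra\ge0$ by Proposition \ref{bog}. We have $f=e-wr$, $\Delta=-re$ and $Q_0=fe$, and the claims follow.\qed

By Lemma \ref{tilt}(1), the slope $\nu_{\beta,w}$ has Harder--Narasimhan filtrations on $\CB_\beta$.

\begin{definition}
A {\em wall} is a polynomial $\varphi=(x-a)(x-b)$ with rational coefficients and real roots $a<b$. For a rational $\beta\in(a,b)$, let $\CS(\varphi)$ consist of the objects $E\in\CB_\beta$ such that

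{\rm(i)} $\la\varphi,E\ra=0$, and $\la\varphi,F\ra\le0$ for all subobjects $F\subset E$;

{\rm(ii)} $\Hom(T,E)=0$ for all zero-dimensional sheaves $T$.
\end{definition}

For $w=-\varphi(\beta)$ the slope $\la\varphi,-\ra/c_\beta$ differs from $\nu_{\beta,w}$ by a constant. By \ref{heart}(2), a nonzero object lies in $\CS(\varphi)$ if and only if it is semistable of slope $0$ for $\la\varphi,-\ra/c_\beta$. In particular it has $c_\beta>0$.

\begin{proposition}\label{indep}
The category $\CS(\varphi)$ does not depend on $\beta$. Its objects satisfy $c_a\ge0$, $c_b\ge0$ and $\Delta=c_ac_b\ge0$.
\end{proposition}

\pf By Proposition \ref{bog}, a semistable sheaf $G$ has $\la\varphi,G\ra\le r(G)\varphi(\mu(G))$. This has two consequences for $Y\in\CB_\beta$.

(a) If $\la\varphi,-\ra\ge0$ on all quotients of $Y$, then all slopes of ${\mathcal H}^0(Y)$ are $\ge b$. Indeed, the last Harder--Narasimhan factor $G$ of this sheaf is a quotient of $Y$. If its slope is finite, then $\varphi(\mu(G))\ge0$ and $\mu(G)>\beta$.

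(b) If $\la\varphi,-\ra\le0$ on all subobjects of $Y$, then all slopes of ${\mathcal H}^{-1}(Y)$ are $\le a$. For this use the subobject $G[1]$, where $G$ is the first factor.

Let $E$ lie in the category $\CS(\varphi)$ defined by means of $\beta$, and let $\beta'\in(a,b)$ be rational. By (a) and (b), $E\in\CB_{\beta'}$. In that category, let $F\subset E$ be the part of the Harder--Narasimhan filtration where $\la\varphi,-\ra/c_{\beta'}$ is positive or infinite. It maximizes $\la\varphi,-\ra$ among the subobjects of $E$.

Statement (a) for $\beta'$ applies to $F$, and (b) applies to $E/F$. Also ${\mathcal H}^{-1}(F)\subset{\mathcal H}^{-1}(E)$, and ${\mathcal H}^0(E/F)$ is a quotient of ${\mathcal H}^0(E)$. So both $F$ and $E/F$ lie in $\CB_\beta$, whence $\la\varphi,F\ra\le0$. This proves the first claim. For the second, let $\beta$ tend to $a$ and to $b$, and use (\ref{disc}).\qed

\subsection{Shrinking a wall}

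Let $0\ne E\in\CS(\varphi)$ have rank $r$ and degree $d$. The function $d-rx=c_x(E)$ is positive on $(a,b)$. Put
$$
\varphi_\tau=\varphi+\tau(d-rx),\qquad\tau_0=\sup_{a<x<b}\frac{-\varphi(x)}{d-rx}<\infty .
$$
For rational $\tau\in[0,\tau_0)$ the polynomial $\varphi_\tau$ is a wall. The intervals between its roots decrease with $\tau$ and shrink to a point $\gamma\in[a,b]$, with $\varphi_{\tau_0}=(x-\gamma)^2$. We have
\begin{equation}\label{move}
\la\varphi_\tau,E\ra=0,\qquad\la x\varphi_\tau,E\ra=\la x\varphi,E\ra+\tau\Delta(E).
\end{equation}

\begin{lemma}\label{shrink}
Either $E\in\CS(\varphi_\tau)$ for all rational $\tau\in[0,\tau_0)$, or for some such $\tau$ the object $E$ is an extension of two objects $F,G\in\CS(\varphi_\tau)$ with $\Delta(F)+\Delta(G)<\Delta(E)$.
\end{lemma}

\pf Suppose that $E\notin\CS(\varphi_{\tau'})$, and work in $\CB_\beta$ with $\beta$ between the roots of $\varphi_{\tau'}$. Apply Lemma \ref{first} to the functions $\tau\mapsto\la\varphi_\tau,F\ra$, $F\subset E$. It gives a rational $\tau\in[0,\tau')$ with $E\in\CS(\varphi_\tau)$, and a subobject $F$ with
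$$
\la\varphi_\tau,F\ra=0,\qquad d\cdot r(F)-r\cdot d(F)>0 .
$$
Enlarge $F$ by the maximal zero-dimensional subobject of $E/F$. This preserves both relations, and now $F$ and $G=E/F$ lie in $\CS(\varphi_\tau)$.

Let $a',b'$ be the roots of $\varphi_\tau$. The vectors $(c_{a'},c_{b'})$ of $F$ and of $G$ have nonnegative entries, and they are linearly independent by the inequality above. Hence
$$
\Delta(E)-\Delta(F)-\Delta(G)=c_{a'}(F)c_{b'}(G)+c_{b'}(F)c_{a'}(G)>0 .\qquad\square
$$

\begin{lemma}\label{line}
Let $L$ be a reflexive sheaf of rank one and degree $n$ with $\Delta(L)=0$. For all rational $a<n<b$,
$$
L\in\CS\big((x-a)(x-n)\big),\qquad L[1]\in\CS\big((x-n)(x-b)\big).
$$
\end{lemma}

\pf Condition (ii) holds by \ref{basic}(3). Since $\Delta=0$, the second alternative of Lemma \ref{shrink} cannot occur. For these objects, shrinking a wall fixes the root $n$ and moves the other root towards it. So it is enough to treat $a\ll0$ and $b\gg0$.

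Fix $\beta<n$. A nonzero subobject $F$ of $L$ in $\CB_\beta$ is a sheaf, and the kernel of the sheaf map $F\to L$ has slopes $\le\beta$. Hence the integer $\la x-n,F\ra$ is $\le0$. If it is zero, then $F$ is a subsheaf of $L$ with small quotient, and $\la(x-a)(x-n),F\ra\le0$ for every $a$. Otherwise, for $a<\beta$,
$$
\la(x-a)(x-n),F\ra\le\la(x-\beta)(x-n),F\ra-(\beta-a).
$$
The first term on the right is bounded above independently of $F$, by Lemma \ref{tilt}(1): the function $\la(x-\beta)(x-n),-\ra$ is nonnegative where $c_\beta=0$, as in the proof of \ref{heart}(2). This proves the claim for $L$.

Now fix $\beta>n$, and let $F$ be a proper nonzero subobject of $L[1]$. The quotient is $G[1]$, where $G\ne0$ is a sheaf with slopes $\le\beta$, and there is an exact sequence
$$
0\to{\mathcal H}^{-1}(F)\to L\to G\to{\mathcal H}^0(F)\to0 .
$$
The map $L\to G$ is nonzero, since ${\mathcal H}^0(F)$ has slopes $>\beta$. So it is injective, and $F=G/L$ is a sheaf with slopes $>\beta$. It is not small, by \ref{basic}(3). Hence $\la x-n,F\ra\ge1$, and for $b>\beta$
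$$
\la(x-n)(x-b),F\ra\le\la(x-n)(x-\beta),F\ra-(b-\beta).
$$
We conclude as before.\qed

\begin{corollary}\label{van}
Let $E\in\CS(\varphi)$, where $\varphi$ has roots $a<b$, and let $n\in\Z$.

{\rm(1)} If $n>b$, then $\Hom(\CO(n),E[i])=0$ for $i\le0$.

{\rm(2)} If $n<a$, then $\Hom(E,\CO(n)[i])=0$ for $i\le1$.
\end{corollary}

\pf Take $\beta\in(a,b)$. The objects $\CO(n)$ in case (1), and $\CO(n)[1]$ in case (2), lie in $\CB_\beta$. By Lemma \ref{line} they are $\nu_{\beta,w}$-semistable for every $w$. Since $\varphi(n)>0$, the slope $\la\varphi,-\ra/c_\beta$ is positive on the first and negative on the second, while it is zero on $E$.\qed

\subsection{Proof of Theorem \ref{bmt}}

\begin{proposition}\label{cubic}
If $E\in\CS(\varphi)$, then $\la x\varphi,E\ra\le0$.
\end{proposition}

\pf Choose a counterexample $(E,\varphi)$ for which the nonnegative integer $\Delta(E)$ is minimal. By (\ref{move}), $\la x\varphi_\tau,E\ra>0$ for all $\tau\in[0,\tau_0]$. In the second alternative of Lemma \ref{shrink}, either $F$ or $G$ would be a smaller counterexample. So $E\in\CS(\varphi_\tau)$ for all rational $\tau<\tau_0$.

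Let $n$ be an integer with $\gamma<n<\gamma+l$. For $\tau$ close to $\tau_0$, both roots of $\varphi_\tau$ lie in $(n-l,n)$. By Corollary \ref{van} and (\ref{serre}), $\Hom(\CO(n),E[i])=0$ unless $i=1$. Thus $\chi(E(-n))\le0$. It follows that
\begin{equation}\label{neg}
\bar\chi(E,m)\le0\qquad\text{for all integers $m$ with }|m+\gamma+2|<2 .
\end{equation}
Put $\theta=m+\gamma+2$. Since $\la(x-\gamma)^2,E\ra=0$, formula \ref{basic}(4) reads
$$
6\bar\chi(E,m)=\la(x-\gamma)^3,E\ra+(3\theta^2-1)\,c_\gamma(E)+(\theta^3-\theta)\,r(E).
$$
The first term equals $\la x\varphi_{\tau_0},E\ra$, so it is positive. Also $c_\gamma(E)\ge0$. Choose $m$ such that $1\le|\theta|<2$ and $\theta\,r(E)\ge0$. Then the other two terms are nonnegative, which contradicts (\ref{neg}).\qed

Now let $E$ be $\nu_{\beta,w}$-semistable. If $c=0$, use \ref{heart}(2). Otherwise $E\in\CS(\varphi)$ for the wall $\varphi=(x-\beta)^2-w-(f/c)(x-\beta)$. Then $\Delta\ge0$ by Proposition \ref{indep}, and Proposition \ref{cubic} gives
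$$
0\ge c\,\la(x-\beta)\varphi,E\ra=cg-wc^2-f(f+wr)=-Q_0(E).
$$
Theorem \ref{bmt} is proved.

\section{Construction of stability conditions}

In this section we prove Theorem \ref{stab}. Write $\CB=\CB_\beta$, $\CA=\CA_{\beta,w}$ and $\nu=\nu_{\beta,w}$. Each $E\in\CA$ sits in an exact sequence
\begin{equation}\label{two}
0\to G[1]\to E\to T\to0,
\end{equation}
where $G\in\CB$ has $\nu$-slopes $\le0$ and $T\in\CB$ has $\nu$-slopes $>0$. In particular $f\ge0$ on $\CA$.

\begin{lemma}\label{pre}
{\rm(1)} The category $\CA$ is noetherian.

{\rm(2)} If $0\ne E\in\CA$ has $f(E)=0$, then $g(E)-sc(E)>0$ for all $s>w$.

{\rm(3)} The subobjects in $\CA$ of a zero-dimensional sheaf are its subsheaves.
\end{lemma}

\pf (1) We check the hypothesis of Lemma \ref{tilt}(2). Let $F_1\subset F_2\subset\cdots$ be objects of $\CB$ with slopes $\le0$ and zero-dimensional quotients. The Harder--Narasimhan filtration of $F_i$ induces that of $F_1$. So the numbers $r,c,f$ of its factors do not depend on $i$, and $c>0$ for each factor. By Theorem \ref{bmt}, $g(F_i)$ is bounded above. A proper inclusion increases $g$ by a positive integer, so the chain stabilizes.

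(2) In (\ref{two}), $T$ is a sheaf of dimension $\le0$, and $G$ is zero or semistable with $f(G)=0$ and $c(G)>0$. In the latter case Theorem \ref{bmt} gives $g(G)\le wc(G)<sc(G)$. Also $g(T)>0$ if $T\ne0$.

(3) A subobject lies in $\CB$, has positive slopes, and has $f=0$. So it is a sheaf of dimension $\le0$. Its map to the given sheaf is injective, because the sheaf kernel also lies in $\CA$.\qed

By (1), (2) and Lemma \ref{tilt}(1), $Z_s$ is a stability function on $\CA$ with Harder--Narasimhan filtrations. Part (3) gives the last claim of the theorem.

For the support property we follow [BMS, \S8]. Fix a rational $s_0>w$ and $0<\varepsilon<s_0-w$, and put $Q=Q_0+\varepsilon\Delta$. For $s\ge s_0$, the restriction of $Q$ to $\ker Z_s=\{f=0,\ g=sc\}$ is
$$
(w+\varepsilon-s)c^2-\varepsilon wr^2,
$$
which is negative definite. So the following result completes the proof.

\begin{proposition}
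If $E\in\CA$ is $Z_s$-semistable for some rational $s\ge s_0$, then $Q(E)\ge0$.
\end{proposition}

\pf By Theorem \ref{bmt}, $Q\ge0$ on $\nu$-semistable objects. If in (\ref{two}) the object $G$ is zero or semistable and $T$ is a sheaf of dimension $\le0$, then
\begin{equation}\label{dual}
Q(E)=Q(G)+c(G)g(T)\ge0 .
\end{equation}
This covers the case $f(E)=0$. We use induction on $f(E)$, whose values are discrete.

Let $f(E)>0$. Then every nonzero subobject of $E$ has $f>0$. The object $E$ is $Z_{s'}$-semistable if and only if, for all $F\subset E$,
$$
\Lambda_F(s'):=\big(g(F)-s'c(F)\big)f(E)-\big(g(E)-s'c(E)\big)f(F)\le0 .
$$

Suppose first that this fails for some rational $s'>s$. By Lemma \ref{first} there are a rational $s''\ge s$ for which $E$ is semistable, and a proper nonzero subobject $F$ of the same phase. Then $F$ and $E/F$ are $Z_{s''}$-semistable and have smaller $f$. By induction their classes $v,v'$ satisfy $Q\ge0$. For a suitable $\kappa>0$ we have $v-\kappa v'\in\ker Z_{s''}$. So the bilinear form of $Q$ satisfies $2\kappa Q(v,v')\ge Q(v)+\kappa^2Q(v')\ge0$, and $Q(v+v')\ge0$.

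Otherwise, letting $s'\to\infty$, we get
\begin{equation}\label{limit}
c(F)f(E)\ge c(E)f(F)\qquad\text{for all }F\subset E .
\end{equation}
If $G=0$, apply this to the first Harder--Narasimhan factor of $E\in\CB$. It shows that $E$ is $\nu$-semistable, and we are done.

If $G\ne0$, apply (\ref{limit}) to $F=G[1]$. Since $c(G[1])<0$, it gives $c(E)<0$, and it can be rewritten as $c(T)f(E)\le c(E)f(T)$. Here the left side is $\ge0$ and the right side is $\le0$. So $c(T)=f(T)=0$, and $T$ is a sheaf of dimension $\le0$. Finally apply (\ref{limit}) to $G'[1]$, where $G'$ is the first Harder--Narasimhan factor of $G$. It gives $\nu(G')\le\nu(G)$. So $G$ is semistable, and (\ref{dual}) applies.\qed

\section{Proof of the factoriality theorem}

\subsection{Rank one sheaves with zero discriminant}

\begin{proposition}\label{trivial}
A reflexive sheaf $L$ of rank one with $\Delta(L)=0$ is isomorphic to $\CO(n)$ for some $n$.
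\end{proposition}

\pf After a twist, $\la x,L\ra=\la x^2,L\ra=0$. By Lemma \ref{line}, $L\in\CS(x^2+x)$ and $L[1]\in\CS(x^2-x)$. Proposition \ref{cubic} for these two objects gives $\la x^3,L\ra=0$. Hence $\bar\chi(L,0)=1$.

For $0\le j\le l-4$, the space $H^2(L(-j))$ is dual to $\Hom(L,\CO(j-l)[1])$, which vanishes by \ref{van}(2). Also $H^0(L(-j))=0$ for $j>0$. Therefore $h^0(L)\ge1$. A nonzero map $\CO\to L$ is injective with small cokernel. By \ref{basic}(1) it splits, so it is an isomorphism.\qed

\subsection{Two-sided ideals}

Let $U$ and $I\subset U$ be as in Theorem \ref{ufd}. Consider the Rees algebra $R=\bigoplus U_nz^n$, so that $R/zR=A$. It is a noetherian domain, Auslander regular and Cohen--Macaulay of dimension $5$, see [Le, Theorems 3.6 and 5.10]. Put
$$
\tilde I=\bigoplus(I\cap U_n)z^n,\qquad J=\tilde I/z\tilde I=\gr I\subset A .
$$
Both are two-sided ideals. The right module $\tilde I$ is reflexive. Indeed, $\tilde I^{**}\subset R$, and inverting $z$ shows that $\tilde I^{**}\subset R\cap I[z^{\pm1}]=\tilde I$. We also write $J$ for the sheaf defined by $J$.

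\begin{lemma}\label{zero}
$\Delta(J)=0$.
\end{lemma}

\pf All Ext groups here are those of graded right $R$-modules, summed over all degrees. The module $\tilde I$ is a second syzygy, so $\GK\Ext^j(\tilde I,R)\le2$ for $j>0$. We have
$$
{\rm R}\!\Hom(\tilde I,\tilde I)=\tilde I\otimes^L_R{\rm R}\!\Hom(\tilde I,R).
$$
So for $i>0$ the space $\Ext^i(\tilde I,\tilde I)$ is filtered by subquotients of the spaces $\Tor_p(\tilde I,\Ext^{p+i}(\tilde I,R))$. Computing these with a finite free resolution of $\tilde I$, we see that its Hilbert function is $O(n)$.

Let $u(t)=h_{\tilde I}/h_R=h_J/h_A$. The alternating sum of the Hilbert series of the $\Ext^i(\tilde I,\tilde I)$ is $u(t)u(t^{-1})h_R(t)$. By the definition of $\la-,J\ra$,
$$
u(e^{-\epsilon})\,u(e^{\epsilon})=1-\Delta(J)\epsilon^2+O(\epsilon^4).
$$
Since $\tilde I$ is two-sided, $\End(\tilde I)$ is a finitely generated torsion free left $R$-module containing $R$. By the above, the Hilbert function of $N=\End(\tilde I)/R$ is
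$$
-C\Delta(J)\,n^2+O(n),\qquad C>0 .
$$
Thus $\GK N\le3$. By the Cohen--Macaulay property for left modules, the extension of $N$ by $R$ splits. As $\End(\tilde I)$ is torsion free, $N=0$. Hence $\Delta(J)=0$.\qed

\noindent{\bf Proof of Theorem \ref{ufd}.}
By Proposition \ref{bog} and Lemma \ref{zero},
$$
0\le\Delta(J^{**})=\Delta(J)-\la x^2,J^{**}/J\ra\le0 .
$$
So the module $J^{**}/J$ has GK-dimension $\le1$, and the sheaf $J^{**}$ is $\CO(n)$ by Proposition \ref{trivial}. A reflexive module has depth $\ge2$, so it is the module of twisted global sections of its sheaf. Hence the $A$-modules $J^{**}$ and $J^*$ are free of rank one. Moreover,
$$
\Ext^1_R(\tilde I,A)=\Ext^1_A(J,A)=\Ext^2_A(J^{**}/J,A)=0 .
$$

We finish with the classical argument for lifting from a hyperplane. Apply $\Hom_R(\tilde I,-)$ to $0\to R(-1)\stackrel z\to R\to A\to0$. Multiplication by $z$ is surjective on $\Ext^1_R(\tilde I,R)$, so this module is zero by Nakayama's lemma. Hence $\tilde I^*/z\tilde I^*\cong J^*$. So $\tilde I^*$ is cyclic and torsion free, and therefore free. It follows that $\tilde I$ is free of rank one, and $J=\bar aA$ for a homogeneous element $\bar a$.

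Since $J$ is two-sided, $A\bar a\subset\bar aA$. These spaces have the same Hilbert series, so they are equal. If $a\in I$ has leading term $\bar a$, then $aU$ and $Ua$ lie in $I$ and have the same associated graded space as $I$. Thus $I=aU=Ua$.\qed

\section{Appendix: Generalities on slopes}

The facts collected here are standard, cf.\ [BMT, \S3] and [PT, \S2]. We include proofs to show that they need no commutativity.

Let $\CC$ be a noetherian heart of a bounded t-structure. Let $\rho,\sigma$ be additive functions with values in $\frac1N\Z$ such that $\rho\ge0$ on $\CC$, and $\sigma(E)\ge0$ whenever $E\in\CC$ has $\rho(E)=0$. The {\em slope} is $\sigma/\rho$, taken to be $+\infty$ if $\rho=0$. A nonzero object is {\em semistable} if no nonzero subobject has larger slope. The objects with $\rho=\sigma=0$ form a Serre subcategory $\CC_0$.

\begin{lemma}\label{tilt}
{\rm(1)} The function $\sigma$ is bounded above on the subobjects of any $E\in\CC$, and Harder--Narasimhan filtrations exist.

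{\rm(2)} Let $\CF$, resp.\ $\CT$, consist of the objects with all slopes $\le0$, resp.\ $>0$. The {\em tilt of $\CC$ at slope $0$} is the heart $\CC^\sharp$ generated by $\CF[1]$ and $\CT$ under extensions. Suppose that every ascending chain in $\CF$ with successive quotients in $\CC_0$ stabilizes. Then $\CC^\sharp$ is noetherian.
\end{lemma}

Thus $\CB_\beta$ is the tilt of $\coh(X)$ for $(\rho,\sigma)=(r,c_\beta)$, and $\CA_{\beta,w}$ is the tilt of $\CB_\beta$ for $(\rho,\sigma)=(c_\beta,f)$.\medskip

\pf (1) Use induction on $\rho(E)$. If there is $F\subset E$ with $0<\rho(F)<\rho(E)$, add the bounds for $F$ and $E/F$. Otherwise each subobject has $\rho=\rho(E)$, and then $\sigma\le\sigma(E)$, or it lies in the maximal subobject $E_0$ with $\rho=0$, and then $\sigma\le\sigma(E_0)$. By boundedness and discreteness, a nonzero $E/E_0$ has a subobject of maximal slope. Take the largest one, pass to the quotient, and repeat.

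(2) Let $E_1\to E_2\to\cdots$ be epimorphisms in $\CC^\sharp$, and let $K_i=\ker(E_1\to E_i)$. Write ${\mathcal H}^j$ for cohomology with respect to $\CC$. Since $\sigma\ge0$ on $\CC^\sharp$, we may assume that $\sigma(K_i)=0$ for all $i$. Then ${\mathcal H}^0(K_i)\in\CC_0$. For large $i$, the quotients ${\mathcal H}^0(E_i)$ of ${\mathcal H}^0(E_1)$ and the subobjects ${\mathcal H}^{-1}(K_i)$ of ${\mathcal H}^{-1}(E_1)$ are constant.

For such $i$, the fixed object ${\mathcal H}^{-1}(E_1)/{\mathcal H}^{-1}(K_i)$ embeds in ${\mathcal H}^{-1}(E_i)$ with cokernel in $\CC_0$. So the maps ${\mathcal H}^{-1}(E_i)\to{\mathcal H}^{-1}(E_{i+1})$ have kernels and cokernels in $\CC_0$. The kernels vanish, because $\CC_0\cap\CF=0$. By hypothesis these maps are eventually isomorphisms.\qed

\begin{lemma}\label{first}
Consider a set of affine functions of one variable with coefficients in $\frac1N\Z$, and let $\tau_1<\tau_2$. Assume that all of them are $\le0$ at $\tau_1$, and that their supremum at $\tau_2$ is positive and finite. Then there is a rational $\tau\in[\tau_1,\tau_2)$ at which all of them are $\le0$ and a strictly increasing one vanishes.
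\end{lemma}

\pf Each function which is positive at $\tau_2$ has a zero in $[\tau_1,\tau_2)$. Fix one such zero $\tau'$. Among these functions, those whose zero lies in $[\tau_1,\tau']$ have bounded coefficients, so there are finitely many of them. Take the smallest of their zeros.\qed

\begin{thebibliography}{LPWZ}\small

\bibitem[AZ]{AZ} M. Artin, J. J. Zhang, {\it Noncommutative projective schemes}, Adv. Math. 109 (1994).

\bibitem[BGK]{BGK} V. Baranovsky, V. Ginzburg, A. Kuznetsov, {\it Quiver varieties and a noncommutative $\PP^2$}, Compositio Math. 134 (2002).

\bibitem[BLMS]{BLMS} A. Bayer, M. Lahoz, E. Macr\`i, P. Stellari, {\it Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[BMS]{BMS} A. Bayer, E. Macr\`i, P. Stellari, {\it The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016).

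\bibitem[BMT]{BMT} A. Bayer, E. Macr\`i, Y. Toda, {\it Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[BH]{BH} A. Braun, C. R. Hajarnavis, {\it Smooth polynomial identity algebras with almost factorial centers}, J. Algebra 299 (2006).

\bibitem[Br]{Br} T. Bridgeland, {\it Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[CJ]{CJ} A. W. Chatters, D. A. Jordan, {\it Non-commutative unique factorisation rings}, J. London Math. Soc. 33 (1986).

\bibitem[DV]{DV} K. De Naeghel, M. Van den Bergh, {\it Ideal classes of three-dimensional Sklyanin algebras}, J. Algebra 276 (2004).

\bibitem[La]{La} A. Langer, {\it Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[LLR]{LLR} S. Launois, T. H. Lenagan, L. Rigal, {\it Quantum unique factorisation domains}, J. London Math. Soc. 74 (2006).

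\bibitem[Le]{Le} T. Levasseur, {\it Some properties of non-commutative regular graded rings}, Glasgow Math. J. 34 (1992).

\bibitem[Li1]{Li1} C. Li, {\it Stability conditions on Fano threefolds of Picard number one}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Li2]{Li2} C. Li, {\it A real reduction of stability conditions}, preprint (2025).

\bibitem[L+]{Lplus} C. Li, Z. Liu, Z. Liu, E. Macr\`i, A. Perry, P. Stellari, X. Zhao, {\it Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LZ]{LZ} C. Li, X. Zhao, {\it The minimal model program for deformations of Hilbert schemes of points on the projective plane}, Algebr. Geom. 5 (2018).

\bibitem[LPWZ]{LPWZ} D.-M. Lu, J. H. Palmieri, Q.-S. Wu, J. J. Zhang, {\it Regular algebras of dimension 4 and their $A_\infty$-Ext-algebras}, Duke Math. J. 137 (2007).

\bibitem[Ma]{Ma} E. Macr\`i, {\it A generalized Bogomolov--Gieseker inequality for the three-dimensional projective space}, Algebra Number Theory 8 (2014).

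\bibitem[MR]{MR} J. C. McConnell, J. C. Robson, {\it Noncommutative Noetherian rings}, Wiley, 1987.

\bibitem[NS]{NS} T. Nevins, J. T. Stafford, {\it Sklyanin algebras and Hilbert schemes of points}, Adv. Math. 210 (2007).

\bibitem[PT]{PT} D. Piyaratne, Y. Toda, {\it Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. 747 (2019).

\bibitem[St]{St} J. T. Stafford, {\it Auslander-regular algebras and maximal orders}, J. London Math. Soc. 50 (1994).

\bibitem[YZ]{YZ} A. Yekutieli, J. J. Zhang, {\it Serre duality for noncommutative projective schemes}, Proc. Amer. Math. Soc. 125 (1997).

\end{thebibliography}
\end{document}
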